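# Moduli spaces of curves carry complete Kähler metrics of negative sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that McMullen's metric on the moduli space $\mathcal M_{g,n}$ has negative sectional curvature and nonpositive curvature operator whenever its parameter is small. Hence $\mathcal M_{g,n}$ has a complete finite-volume Kähler metric with $-1\le K<0$ that is bi-Lipschitz to the Teichmüller metric. This answers a question of Brock, Farb and McMullen and disproves a conjecture of Farb. It also answers two questions of Liu and Wu: Teichmüller space admits a Lipschitz diffeomorphism onto Euclidean space, and so is hyperspherical.

## 1. Introduction

Let $\mathcal T$ be the Teichmüller space of surfaces of genus $g$ with $n$ punctures, of complex dimension $N=3g-3+n\ge1$. A metric on the orbifold $\mathcal M_{g,n}$ means a metric on $\mathcal T$ invariant under the mapping class group.

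**Question** (Brock–Farb–McMullen; [BF], see [Wu1, §1]). Does $\mathcal M_{g,n}$ admit a complete Riemannian metric of nonpositive sectional curvature?

Farb conjectured that for $g\ge2$ there is no such metric on $\mathcal M_g$ with finite volume and curvature bounded below [Fa, Conjecture 4.4].

The same issue underlies the work of Liu and Wu [LW] on scalar curvature. Gromov and Lawson [GL] proved that a metric dominating a complete nonpositively curved metric cannot have positive scalar curvature. Having no such comparison metric on $\mathcal T$, Liu and Wu used asymptotic dimension instead. They asked whether $\mathcal T$, with the Teichmüller metric, is hyperspherical. They also asked whether it has a proper $1$-Lipschitz map of degree one to $\mathbb R^{2N}$, and whether that map can be a diffeomorphism.

### Previous results

For $N\ge2$ the following was known.

* The Teichmüller metric is complete but not nonpositively curved (Masur [Ma]). It has coarse substitutes for nonpositive curvature, such as bicombings; see [Du].
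* The Weil–Petersson metric has negative sectional curvature (Tromba [Tr], Wolpert [W2]) and nonpositive curvature operator (Wu [Wu2]). It is incomplete.
* McMullen [Mc] constructed a complete Kähler metric of finite volume and bounded curvature, bi-Lipschitz to the Teichmüller metric.
* Liu, Sun and Yau [LSY] constructed such a metric whose Ricci and holomorphic sectional curvatures are pinched between negative constants.
* There is no complete finite-volume metric of pinched negative curvature (Ivanov [Iv], Brock–Farb [BF]). There is no complete metric with $K\le-1$ at all (Wu [Wu1]).

### Results

Let $h$ be the Weil–Petersson metric. Fix $\chi\in C^\infty(0,\infty)$ such that $\chi(t)=0$ for large $t$ and $\chi(t)-\log t$ is constant for small $t$. Define
$$
f=\sum_\gamma\chi(\ell_\gamma),\qquad (h_\delta)_{i\bar j}=h_{i\bar j}+\delta f_{i\bar j}.
$$
The sum runs over simple closed geodesics, $\ell_\gamma$ is hyperbolic length, and subscripts on $f$ denote derivatives. The sum is locally finite and invariant. Up to normalization, McMullen's metric is the case $\chi(t)=-\operatorname{Log}(\varepsilon/t)$, where $\operatorname{Log}$ is his cut-off logarithm.

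For a Kähler metric $h$ and a Hermitian matrix $H$, put
$$
R_{i\bar jk\bar l}=\partial_k\partial_{\bar l}h_{i\bar j}-h^{\bar qp}\,\partial_kh_{i\bar q}\,\partial_{\bar l}h_{p\bar j},
\qquad Q_h(H)=R_{i\bar jk\bar l}H^{i\bar j}H^{k\bar l}.
$$
With this sign, $Q_h$ is positive definite exactly when the curvature operator is negative definite on real $(1,1)$-bivectors. The operator vanishes on their orthogonal complement. If independent real vectors have $(1,0)$-parts $\xi,\eta$, their sectional curvature is a negative multiple of $Q_h(H)$, where $H^{i\bar j}=\sqrt{-1}(\xi^i\bar\eta^j-\eta^i\bar\xi^j)$ and $H\ne0$.

**Theorem A.** *There are $\delta_0,C>0$, depending only on $g,n,\chi$, such that for $0<\delta<\delta_0$ the following hold.*

1. *$h_\delta$ is a complete Kähler metric on $\mathcal M_{g,n}$ of finite volume and bounded curvature, bi-Lipschitz to the Teichmüller metric.*
2. *At every point, $Q_{h_\delta}(H)\ge(1-C\delta)\,Q_h(H)>0$ for all Hermitian $H\neq0$. In particular, every sectional curvature of $h_\delta$ is negative, and its curvature operator is nonpositive.*
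3. *The Ricci and holomorphic sectional curvatures of $h_\delta$ are bounded above by negative constants.*

Part 1 is McMullen's theorem. Parts 2 and 3 are new.

**Corollary B.** *$\mathcal M_{g,n}$ has a complete finite-volume Kähler metric with $-1\le K<0$. Farb's conjecture is false for every $g\geq 2$.*

By [Wu1], when $N\geq2$ the upper bound $0$ cannot be replaced by a negative constant.

**Corollary C.** *Give $\mathcal T$ the Teichmüller distance $d_T$.*

1. *There is a $1$-Lipschitz diffeomorphism $\mathcal T\to\mathbb R^{2N}$. In particular, $\mathcal T$ is hyperspherical.*
2. *Suppose a Riemannian metric on $\mathcal T$, not necessarily invariant, has distance $d\ge d_T/A-A'$, where $A,A'>0$. Then on every closed Teichmüller ball of radius $R\ge C_{g,n}AA'$, the minimum of its scalar curvature is at most $C_{g,n}A^2/R^2$.*

Part 1 answers the questions of Liu and Wu. Part 2 is a quantitative form of their Theorem 1.2.

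### Method

Theorem A does not follow from a compactness argument. The Weil–Petersson curvature tends to zero on many planes, at rates involving several short lengths at once. Moreover, $\delta\,\partial\bar\partial f$ dominates $h$ in some directions once a geodesic is much shorter than $\delta$.

We measure everything with one matrix $W$, the Green matrix of $2-\Delta$ between the curves of a pants decomposition. It bounds $Q_h$ from below, and it bounds the derivatives of length functions from above. Only one unfavourable off-diagonal term escapes these estimates. A maximum principle bounds that term with a constant close to $\pi$, and a favourable term of the same shape has constant at least $4$.

## 2. Notation and quoted facts

Fix $X\in\mathcal T$. By Bers' theorem it has a pants decomposition $\alpha_1,\dots,\alpha_N$ with lengths $\ell_i\le L=L(g,n)$. Put $\Lambda=\operatorname{diag}(\ell_i)$.

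**Constants in $\lesssim$, $\asymp$ and $O(\cdot)$, and constants called $C$, depend only on $g,n,\chi$. They never depend on $X$ or $\delta$.**

The annular cover $\hat X_i$ associated with $\alpha_i$ has metric
$$
ds^2+\cosh^2\!s\,dx^2=\sec^2\!\sigma\,|dz|^2,\qquad z=x+\sqrt{-1}\,\sigma,\quad x\in\mathbb R/\ell_i\mathbb Z,\quad \tan\sigma=\sinh s.
$$
The collar is $\mathcal C_i=\{|s|<w_i\}$, where $\sinh w_i\sinh(\ell_i/2)=1$. Thus $e^{-w_i}\asymp\ell_i$. The collars and the standard open cusp neighbourhoods embed disjointly in $X$ [Bu]. Call a point *thick* if it lies in none of them. The injectivity radius at thick points is $\gtrsim1$.

Fix $s_0=s_0(L)>0$ with $s_0<w_i$, and put $U_i=\{|s|\le s_0\}\subset\mathcal C_i$. This set has diameter $O(1)$ and area $\asymp\ell_i$.

Tangent vectors to $\mathcal T$ are harmonic Beltrami differentials, and $h(\mu,\nu)=\int_X\mu\bar\nu\,dA$. On $\hat X_i$ we identify $\mu$ with its coefficient, which is $\cos^2\sigma$ times an antiholomorphic function. Put $v^i=\partial\log\ell_i$ and $G=(2-\Delta)^{-1}$, where $\Delta\le0$. We write $G(y,y')$ for the kernel of $G$ on $X$.

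We use four known facts.

**(F1) Gradient of length** ([Ga], [W1]; see [W3, §2]). Let $\nu_i$ be the sum of $\frac2\pi\cos^2\!\sigma\,d\bar z/dz$ over all lifts of $\alpha_i$ to the hyperbolic plane $\mathbb H$. Then
$$
2\ell_i\,v^i(\mu)=\int_{\alpha_i}\mu\,dx=h(\mu,\nu_i).
$$
The Fenchel–Nielsen twist along $\alpha_i$ is represented by $\frac{\sqrt{-1}}2\nu_i$. Note that the mean of $\mu$ on a circle $\{s=\text{const}\}\subset \hat X_i$ is $2v^i(\mu)\operatorname{sech}^2s$.

**(F2) Comparability** (Wolpert [W3, §§1.3, 4]). We have $h\asymp\sum_i\ell_i|v^i|^2$.

Let $\mu_1,\dots,\mu_N$ be the basis dual to $v^1,\dots,v^N$. Tensors at $X$ are written in this basis. In particular $v^p_i$ is the Kronecker symbol.

**(F3) Curvature** ([Tr], [W2]; see [W4] for punctured surfaces).
$$
R_{i\bar jk\bar l}=2\int_X G(\mu_i\bar\mu_j)\,\mu_k\bar\mu_l\,dA+2\int_X G(\mu_i\bar\mu_l)\,\mu_k\bar\mu_j\,dA .
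$$

**(F4) Hessian of length** (Wolf [Wf, Theorem 1.1]). With $M=(1-\partial_x^2)^{-1}$ on $\alpha_p$,
$$
\operatorname{Hess}_h\ell_p(\mu,\mu)=2\int_{\alpha_p}G(|\mu|^2)\,dx+\int_{\alpha_p}\operatorname{Im}\mu\cdot M(\operatorname{Im}\mu)\,dx .
$$

Wolf states (F4) for closed surfaces, but cusps do not affect the calculation. Indeed, solve his equation $\Delta\log\mathcal H=2\mathcal H-2\epsilon^2|\mu|^2/\mathcal H-2$ in bounded functions by the implicit function theorem. This gives the hyperbolic metric
$$
(1+2\epsilon^2G(|\mu|^2))\sec^2\!\sigma\,|dz+\epsilon\mu\,d\bar z|^2+O(\epsilon^3).
$$
The $\epsilon^2$-coefficient of the length of the curve $\sigma=\epsilon q(x)$ is
$$
\int\Big(G(|\mu|^2)+\tfrac12(\operatorname{Im}\mu+q')^2+\tfrac12q^2\Big)dx.
$$
Minimizing over $q$ gives (F4), since harmonic Beltrami coordinates are normal at the origin [Ah].

In holomorphic normal coordinates for $h$, separating types in (F4) gives
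$$
\partial_i\partial_{\bar j}\ell_p=\int_{\alpha_p}G(\mu_i\bar\mu_j)+\frac14\int_{\alpha_p}\bar\mu_j\,M\mu_i,
\qquad
\partial_i\partial_k\ell_p=-\frac14\int_{\alpha_p}\mu_i\,M\mu_k. \tag{2.1}
$$

## 3. The Green matrix

On $\mathbb H$, the kernel of $G$ is positive, has a logarithmic singularity, and is $\asymp e^{-2d}$ at distance $d\ge1$. Also $G1=\frac12$. Integrating the kernel outside a ball gives
$$
G1_\Omega\lesssim e^{-d(\cdot,\Omega)}\qquad\text{for measurable }\Omega\subset X. \tag{3.1}
$$

Define $\phi(s)=\frac1\pi(1-\theta\cot\theta)$, where $\sin\theta=\operatorname{sech}s$ and $0<\theta\le\frac\pi2$. For $s\ne0$, differentiation gives
$$
\phi''=\phi+\tfrac1\pi\operatorname{sech}^2s,\qquad \phi'\tanh s=\phi-\tfrac1\pi\operatorname{sech}^2s. \tag{3.2}
$$
Moreover,
$$
\phi(0)=\tfrac1\pi,\quad \phi'(0^\pm)=\mp\tfrac12,\quad \phi\asymp e^{-2|s|},\quad
\int_{\mathbb R}\phi\operatorname{sech}^3s\,ds=\tfrac14,\quad |\phi'|\le2\phi. \tag{3.3}
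$$
For the last inequality, $r=-\phi'/\phi$ is positive on $s>0$ and solves $r'=r^2-r\tanh s-2$. It would blow up if it ever exceeded $2$.

Let $E_i=\sum_{\tilde\alpha_i}\phi(d(\cdot,\tilde\alpha_i))$, summed over the lifts of $\alpha_i$. Then $(2-\Delta)E_i$ is arclength measure on $\alpha_i$, so $\int_XE_iF\,dA=\int_{\alpha_i}GF$ for bounded $F$. The function $\log E_i$ is $2$-Lipschitz. Comparing lift by lift and using (3.1),
$$
|\nu_i|\lesssim E_i\asymp G1_{U_i}\lesssim e^{-d(\cdot,\alpha_i)},\qquad E_i\ge\tfrac1\pi\ \text{ on }\alpha_i .
$$
Define
$$
W_{ij}=\int_{\alpha_i}E_j\,dx,\qquad \kappa_{ij}=W_{ij}/\ell_i .
$$
The matrix $W$ is symmetric with positive entries, and $\kappa_{ij}$ is the mean of $E_j$ on $\alpha_i$. We have
$$
W_{ii}\asymp\ell_i,\qquad W_{ij}\lesssim\min(\ell_i,\ell_j),\qquad E_j\asymp\kappa_{ij}\ \text{ on }U_i .
$$

Call a bounded positive continuous function $\eta$ a *weight* if $\eta(y)\asymp\eta(y')$ whenever $d(y,y')\le1$. For a weight, $G\eta(y)\asymp\int_{\mathbb H}e^{-2d(y,\cdot)}\eta\,dA$. Hence $G\eta$ is a weight and $\eta\lesssim G\eta$. In particular,
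$$
E_{ij}:=G(E_iE_j)\quad\text{is a weight, and}\quad E_iE_j\lesssim E_{ij}.
$$

The next lemma plays the role of the "3G inequality" of potential theory.

**Lemma 3.1.** *Let $\eta$ be a weight with $(2-\Delta)\eta\ge0$ as a distribution. If $0\le V\lesssim e^{-d(\cdot,y)}$ for some $y\in X$, then $G(V\eta)\lesssim\eta$.*

*Proof.* Cover the thick points by $O(1)$ closed unit balls, and cut the collars and cusps into closed annuli of width $\asymp1$. This covers $X$ by sets $\Omega_m$ of diameter $O(1)$. For $R\ge1$, only $O(R)$ of them meet the ball $B(y,R)$. Therefore $\sum_m\sup_{\Omega_m}V\lesssim1$.

It now suffices to show $G(1_\Omega\eta)\le C\eta$ for each $\Omega=\Omega_m$. On $\Omega$ this holds because $G(1_\Omega\eta)\le\frac12\sup_\Omega\eta$. The positive part of $G(1_\Omega\eta)-C\eta$ is then bounded and subharmonic on $X$. Since $X$ is a compact surface with finitely many punctures, this function is constant. It vanishes on $\Omega$, so it is zero. ∎

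**Lemma 3.2.** *For all indices:*

* *(a) $W_{ik}W_{kj}\lesssim\ell_kW_{ij}$;*
* *(b) $E_{ij}(y)\lesssim W_{ij}$ if $y$ is thick;*
* *(c) $E_i(y)\lesssim W_{pi}/\ell_p^2$ if $y\in\partial\mathcal C_p$.*

*Proof.* If $\Omega$ has diameter $O(1)$, then (3.1) and Lemma 3.1 give
$$
\int_\Omega E_{ij}\,dA=\int_XE_jE_i\,G1_\Omega\,dA=\int_{\alpha_j}G(E_i\,G1_\Omega)\lesssim\int_{\alpha_j}E_i=W_{ij}.
$$
For (a), take $\Omega=U_k$, where $E_{ij}\gtrsim\kappa_{ki}\kappa_{kj}$. For (b), take $\Omega=B(y,1)$. For (c), use $E_i(y)E_p(y)\lesssim W_{pi}$ and $E_p(y)\ge\phi(w_p)\asymp\ell_p^2$. ∎

Write $A=O(\kappa)$ if $|A_{ij}|\lesssim\kappa_{ij}$ for all $i,j$. Call an array $S_I$ with at least two indices *localized* if
$$
|S_I|\lesssim W_{ab}\quad\text{for any two entries }a,b\text{ of }I.
$$
Throughout, "two entries" means entries in different positions, whose values may be equal. Bars on indices are ignored in these bounds.

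Lemma 3.2(a) says
$$
\kappa_{ik}\kappa_{kj}\lesssim\kappa_{ij},\qquad W_{ik}\kappa_{kj}\lesssim W_{ij}. \tag{3.4}
$$
This has three consequences.

* The matrices $O(\kappa)$ include the identity, have bounded entries, and are closed under products.
* If $A=O(\kappa)$ and $|\det A|\gtrsim1$, then $A^{-1}=O(\kappa)$, by the Cayley–Hamilton theorem.
* If $S$ is localized and $A=O(\kappa)$, then $\sum_aS_{\cdots a\cdots}A_{ai}$ is localized.

The first identity below is a form of Riera's formula [Ri].

**Lemma 3.3.** *We have $h(\nu_i,\nu_j)=2W_{ij}$. Consequently $(h_{i\bar j})=2\Lambda\kappa^{-1}$ and $\kappa^{-1}=O(\kappa)$.*

*Proof.* The number $h(\nu_i,\nu_j)=\int_{\alpha_j}\nu_i$ is real, because twisting along $\alpha_i$ preserves $\ell_j$.

By (3.2), the Hessian of $\phi(s)$ in a unit direction at angle $\vartheta$ to $\partial_x$ is $\phi-\frac1\pi\operatorname{sech}^2s\cos2\vartheta$. Summing over lifts gives $\partial_x^2E_i=E_i-\frac12\operatorname{Re}\nu_i$ along $\alpha_j$. When $i=j$, the lift along which we differentiate contributes zero to both sides. Integration over $\alpha_j$ proves the first assertion.

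By (F1), the Gram matrix of the $v^i$ is therefore $\frac12\Lambda^{-1}W\Lambda^{-1}$. Its inverse is $2\Lambda\kappa^{-1}$. Now (F2) gives $\det\kappa\asymp1$, so $\kappa^{-1}=O(\kappa)$. ∎

## 4. Derivatives of length functions

Near $X$, put
$$
\rho^p=-1/\ell_p,\qquad f^\circ=f-\sum_p\log\ell_p .
$$
Call an index string *mixed* if it has one or two unbarred entries and one or two barred entries. The next proposition refines McMullen's observation that $1/\ell$ is almost pluriharmonic.

**Proposition 4.1.** *There are holomorphic coordinates $t^i$ centred at $X$, with $dt^i=v^i$ and $\partial_kh_{i\bar j}=0$ at $X$, in which the following hold at $X$.*

* *(a) For mixed $I$, the arrays $f^\circ_I$ and $\rho^p_I$ (with $p$ fixed) are localized.*
* *(b) For mixed $I$ and any entry $a$ of $I$, we have $|\rho^p_I|\lesssim W_{pa}/\ell_p^2$.*
* *(c) $\ell_p\rho^p_{ik}=-3v^p_iv^p_k+B^p_{ik}$, where $|B^p_{ik}|\lesssim W_{pi}W_{pk}$.*

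*Proof.* We first prove (a) and (b) in a chart given by twisting and grafting, and then change coordinates.

**Step 1: the chart.** Fix a smooth real function $\beta(\sigma)$ of integral $1$, supported in $\{|s|<s_0\}$ and independent of $X$. For small $\zeta\in\mathbb C^N$, define a metric $m_\zeta$ by
$$
m_\zeta=\sec^2\!\sigma\,|dz+\zeta_i\beta(\sigma)\,d\sigma|^2\quad\text{on }\mathcal C_i,
$$
leaving the metric unchanged elsewhere. Its Beltrami coefficient is holomorphic in $\zeta$. Real $\zeta_i$ gives the Fenchel–Nielsen twist, and $\partial/\partial\zeta_i=\frac{\sqrt{-1}}2\nu_i$ at $0$. By Lemma 3.3,
$$
A_{pi}:=v^p(\partial/\partial\zeta_i)=\tfrac{\sqrt{-1}}2\kappa_{pi},\qquad A^{-1}=O(\kappa).
$$
So $\zeta$ is a holomorphic chart near $X$. Also $\mu_i=\sum_a\nu_a(\kappa^{-1})_{ai}$, which gives
$$
|\mu_i|\lesssim1\ \text{ on }X,\qquad |\mu_i|\lesssim\kappa_{pi}\ \text{ on }\alpha_p. \tag{4.1}
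$$
In Steps 2–4, $\partial^I$ and the subscript $I$ denote derivatives in $\zeta,\bar\zeta$ at $0$, with $1\le|I|\le4$.

**Step 2: the hyperbolic metric.** Let $\|\cdot\|_{k,y}$ be the $C^{k,1/2}$ norm on the unit ball about a lift of $y$ to $\mathbb H$. The complete hyperbolic metric conformal to $m_\zeta$ is $\hat m_\zeta=e^{2u}m_\zeta$, where
$$
\Delta_\zeta u=e^{2u}+K_\zeta
$$
and $K_\zeta$ is the curvature of $m_\zeta$. By the implicit function theorem in the norm $\sup_y\|\cdot\|_{2,y}$, the solution is smooth in $\zeta$ and vanishes at $\zeta=0$. We claim that
$$
\|u_I\|_{2,y}\lesssim E_a(y),\qquad \|u_I\|_{2,y}\lesssim E_{ab}(y) \tag{4.2}
$$
for any entry $a$, respectively any two entries $a,b$, of $I$.

Differentiation gives $(2-\Delta)u_I=F_I$, where $F_I$ is a universal linear combination of the terms
$$
u_{I_1}\cdots u_{I_r}\ \ (I=I_1\sqcup\dots\sqcup I_r,\ r\ge2),\qquad
(\partial^J\Delta_\zeta)u_{I\setminus J}\ \ (\emptyset\ne J\subsetneq I),\qquad \partial^IK_\zeta .
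$$
The derivatives $\partial^Jm_\zeta$, $\partial^J\Delta_\zeta$ and $\partial^JK_\zeta$ vanish unless all entries of $J$ have the same value $c$. In that case their coefficients are supported in $U_c$ and bounded in every $C^k$. Their local norms are therefore $O(E_c^2)$.

Put $V=\sum_cE_c$. By induction on $|I|$,
$$
\|F_I\|_{0,y}\lesssim (VE_a)(y),\qquad \|F_I\|_{0,y}\lesssim(E_aE_b+VE_{ab})(y).
$$
In the second bound, $VE_{ab}$ covers the terms in which both chosen entries fall on the same derivative of $u$. The term $E_aE_b$ covers all the others.

Apply $G$, and use Lemma 3.1 for each summand of $V$. This gives $|u_I|\lesssim E_a$ and $|u_I|\lesssim E_{ab}$. All these bounding functions are weights, so interior Schauder estimates on $\mathbb H$ give (4.2). By the product rule, $\partial^I\hat m_\zeta$ satisfies (4.2) as well.

**Step 3: loops of bounded length.** Call a function of $\zeta$ *$y$-controlled* if each derivative $\partial^I$ is $O(E_a(y))$ for every entry of $I$, and $O(E_{ab}(y))$ for every two entries. A smooth function of $y$-controlled functions is $y$-controlled, provided its derivatives through order four are $O(1)$. This follows from $E_a\lesssim1$ and $E_aE_b\lesssim E_{ab}$.

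Let $\gamma$ be an essential nonperipheral loop at $y$ of length $O(1)$. In the metric $\hat m_\zeta$, let $\ell(\zeta)$ be the length of the closed geodesic freely homotopic to $\gamma$. Let $\lambda(\zeta)$ be the length of the geodesic loop at $y$ homotopic to $\gamma$. We claim that $\cosh\ell$ and $\cosh\lambda$ are $y$-controlled.

The hyperboloid model gives a flat connection on $TX\oplus\mathbb R$:
$$
\nabla'_\xi(\eta,r)=\big(\nabla^{\hat m_\zeta}_\xi\eta+r\xi,\ \ \xi r+\hat m_\zeta(\xi,\eta)\big).
$$
Its holonomy along $\gamma$ has trace $1+2\cosh\ell$, and its $(\mathbb R,\mathbb R)$ entry is $\cosh\lambda$. In an $m_0$-parallel orthonormal frame, parallel transport solves a linear ODE with bounded coefficients on an interval of length $O(1)$. The coefficients are universal smooth functions of the unit tangent and the $1$-jet of $\hat m_\zeta$. They are $y$-controlled by Step 2. Differentiating the ODE proves the claim.

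We apply this to $f^\circ$. The function $\chi(\ell_p)-\log\ell_p$ is constant for small $\ell_p$, so it is a smooth function of $\cosh\ell_p$ with bounded derivatives. The circles of $\partial\mathcal C_p$ have length $O(1)$. Hence this function is $y$-controlled for $y\in\partial\mathcal C_p$.

Every other geodesic contributing to $f^\circ$ has length $O(1)$ and crosses a collar. It therefore has length $\asymp1$ and passes through a thick point. There are $O(1)$ such geodesics, by the injectivity radius bound at thick points. Lemma 3.2(b) now shows that $\partial^If^\circ$ is localized for $2\le|I|\le4$.

**Step 4: reciprocal lengths.** Give $\hat X_p$ the metric $\hat m_\zeta$. Write $\ell=\ell_p(\zeta)$, and let $\sigma_\zeta\in(-\frac\pi2,\frac\pi2)$ be the angular coordinate of this hyperbolic annulus. The function $\sigma_\zeta/\ell$ is harmonic with flux $1$.

The original collar $\mathcal C_p$ has the conformal coordinate $z+\zeta_p\int\beta\,d\sigma$. In this coordinate it is a flat cylinder of circumference $\ell_p(0)$ and height $\text{const}+\operatorname{Im}\zeta_p$. The difference between the means of $\sigma_\zeta/\ell$ on its two boundary circles equals height divided by circumference.

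For $y\in\partial_\pm\mathcal C_p$, let $\lambda_y(\zeta)$ be the length of the geodesic loop at $y$ going once around the annulus. Hyperbolic trigonometry gives $\cos\sigma_\zeta(y)=\sinh(\ell/2)/\sinh(\lambda_y/2)$. We obtain the exact identity
$$
\frac{\pi}{\ell_p(\zeta)}=\text{const}+\frac{\operatorname{Im}\zeta_p}{\ell_p(0)}
+\sum_\pm\ \operatorname*{mean}_{y\in\partial_\pm\mathcal C_p}\Psi\big(\ell_p(\zeta),\lambda_y(\zeta)\big), \tag{4.3}
$$
where the means are taken with respect to $dx$ and
$$
\Psi(\ell,\lambda)=\frac1\ell\arcsin\frac{\sinh(\ell/2)}{\sinh(\lambda/2)} .
$$

At $\zeta=0$, the pair $(\ell,\lambda_y)$ lies on the fixed compact arc
$$
0\le\ell\le L,\qquad \sinh(\lambda/2)=\cosh(\ell/2).
$$
On this arc the argument of $\arcsin$ is at most $\tanh(L/2)<1$. So $\Psi$ is analytic near the arc, including at $\ell=0$, and it is even in $\ell$. It is therefore a smooth function of $(\cosh\ell,\cosh\lambda)$ with bounded derivatives.

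By Step 3, the integrand in (4.3) is $y$-controlled. The other terms on the right are affine. Lemma 3.2(b),(c) gives the bounds in (a) and (b) for all $\partial^I\rho^p$ with $2\le|I|\le4$, whether or not $I$ is mixed.

**Step 5: normal coordinates.** Since $h$ is Kähler, there are normal coordinates $t$ of the form
$$
\zeta_a=\sum_i(A^{-1})_{ai}t^i+\tfrac12\sum_{i,k}\Gamma^a_{ik}t^it^k ,\qquad \Gamma^a_{ik}=\Gamma^a_{ki}.
$$
On $\alpha_p$, write $\mu_i=2v^p_i+\mu_i^\perp$, where $\mu_i^\perp$ has mean zero. Then (2.1) gives the formula in (c), with
$$
B^p_{ik}=-\frac1{4\ell_p}\int_{\alpha_p}\mu_i^\perp M\mu_k^\perp .
$$
On functions of mean zero, $M$ has $L^2$ operator norm at most $(\ell_p/2\pi)^2$. By (4.1), $|B^p_{ik}|\lesssim\ell_p^2\kappa_{pi}\kappa_{pk}=W_{pi}W_{pk}$. This proves (c).

To bound $\Gamma$, use the chain rule:
$$
\ell_p^2\rho^p_{ik}=\sum_{a,b}\ell_p^2\,(\partial_{\zeta_a}\partial_{\zeta_b}\rho^p)(A^{-1})_{ai}(A^{-1})_{bk}
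+\tfrac{\sqrt{-1}}2\sum_a\ell_a\Gamma^a_{ik}\,\kappa_{ap}.
$$
As an array in the three indices $p,i,k$, the left side is localized by (c). The first sum is localized by Step 4. Hence the last sum is localized. Contracting it with $\kappa^{-1}$ shows that $\ell_a\Gamma^a_{ik}$ is localized, that is,
$$
|\Gamma^a_{ik}|\lesssim\min(\kappa_{ai},\ \kappa_{ak},\ W_{ik}/\ell_a). \tag{4.4}
$$

A mixed $t$-derivative is a sum of terms of the following form. Take a $\zeta$-derivative $S$ of order between two and four, and contract each of its indices $a$ with $(A^{-1})_{ai}$, with $\Gamma^a_{ik}$, or with a conjugate of one of these.

Choose two of the resulting indices. If they come from different positions $a,b$ of $S$, use $\kappa_{ai}W_{ab}\kappa_{bj}\lesssim W_{ij}$. If they come from the same factor $\Gamma^a_{ik}$, use $|S_{\cdots a\cdots}|\lesssim\ell_a$ and the last bound in (4.4). This proves (a). Part (b) follows in the same way from $W_{pa}\kappa_{ai}\lesssim W_{pi}$. ∎

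From now on all derivatives are taken in the coordinates $t$, at $X$. Put $T^p_I=\ell_p\rho^p_I$. For mixed $I$, any two entries $a,b$, and any entry $c$, the proposition gives
$$
|T^p_I|\lesssim\ell_pW_{ab},\qquad |T^p_I|\lesssim\sqrt{W_{pc}W_{ab}} . \tag{4.5}
$$
The second bound is the geometric mean of those from (a) and (b).

## 5. Three inequalities

For Hermitian $H$, put $\|H\|^2=\sum_{i,j}W_{ij}|H^{i\bar j}|^2$.

**Lemma 5.1.** $Q_h(H)\gtrsim\|H\|^2$.

*Proof.* Put $H(y,y')=\sum H^{i\bar j}\mu_i(y)\overline{\mu_j(y')}$. The first term of (F3) contributes a nonnegative number, because $H(y,y)$ is real and $G$ is a positive operator. The second contributes
$$
2\iint_{X\times X}G(y,y')\,|H(y,y')|^2\,dA\,dA' .
$$

We have $G(y,y')\gtrsim\sum_\gamma e^{-2d(y,\gamma y')}$, summed over the deck group. This sum changes by a bounded factor when $y$ and $y'$ move a bounded distance. Its integral over $y'\in\alpha_j$ is $\asymp E_j(y)$. Hence $G\gtrsim W_{ij}/(\ell_i\ell_j)$ on $U_i\times U_j$.

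By (F1), the mean of $H(y,y')$ over a product of two circles in $U_i\times U_j$ is $4H^{i\bar j}\operatorname{sech}^2s\operatorname{sech}^2s'$. By Cauchy–Schwarz, the contribution of $U_i\times U_j$ is $\gtrsim W_{ij}|H^{i\bar j}|^2$. Sum over these disjoint sets. ∎

**Lemma 5.2.** *The Hermitian form $T^p(\xi)=\sum T^p_{i\bar j}\xi^i\bar\xi^j$ is positive semidefinite, and*
$$
T^p(\xi)\ \ge\sum_{q\ne p,\ \ell_q\le1/2}\kappa_{pq}|\xi^q|^2-C\ell_p|\xi^p|^2 .
$$

The semidefiniteness is due to Wolpert [W3].

*Proof.* Let $\mu=\sum\xi^i\mu_i$. We have $T^p_{i\bar j}=\ell_p^{-1}\partial_i\partial_{\bar j}\ell_p-2v^p_iv^p_j$. Keeping only the constant Fourier mode in the $M$-term of (2.1) gives
$$
T^p(\xi)\ge\frac1{\ell_p}\int_XE_p|\mu|^2\,dA-|\xi^p|^2. \tag{5.1}
$$
Unfold the integral and apply Cauchy–Schwarz on circles. By (3.3),
$$
\int_XE_p|\mu|^2\,dA=\int_{\hat X_p}\phi\,|\mu|^2\,dA\ge4\ell_p|\xi^p|^2\int_{\mathbb R}\phi\operatorname{sech}^3s\,ds=\ell_p|\xi^p|^2 .
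$$
Thus $T^p\ge0$.

For the second assertion, estimate the integral in (5.1) on the disjoint collars. On $\mathcal C_p$ we have $E_p\ge\phi(s)$. The same calculation over $|s|<w_p$ gives a contribution of at least $\ell_p(1-C\ell_p)|\xi^p|^2$.

Now let $q\ne p$ and $\ell_q\le\frac12$. Then $w_q>\frac12$. Since $\log E_p$ is $2$-Lipschitz, $E_p\ge e^{-1/2-2|s|}W_{pq}/\ell_q$ on $\mathcal C_q$. This collar contributes at least
$$
4e^{-1/2}W_{pq}|\xi^q|^2\int_{-1/2}^{1/2}e^{-2|s|}\operatorname{sech}^3s\,ds
\ \ge\ \frac{4e^{-1/2}(1-e^{-1})}{\cosh^3(1/2)}\,W_{pq}|\xi^q|^2 .
$$
The numerical factor is $1.069\ldots$, which exceeds $1$. ∎

We now write $h,h_\delta$ for the matrices of the metrics at $X$, and $\mathbf 1$ for the identity matrix.

**Lemma 5.3.** *There is $\delta_1=\delta_1(g,n,\chi)\in(0,1)$ such that for $0<\delta<\delta_1$,*
$$
h_\delta\asymp\Lambda+\delta\mathbf 1\qquad\text{and}\qquad h_\delta\ge\delta\mathbf 1
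$$
*as Hermitian forms. The Hermitian matrix $Z=\delta h_\delta^{-1}$ satisfies*
$$
0<Z_{pp}\le1,\qquad |Z_{pq}|\lesssim\frac{W_{pq}}{\ell_p\ell_q},\qquad |Z_{pq}|\le(\pi+C\delta)\kappa_{pq}\le4\kappa_{pq}.
$$

*Proof.* We have $h_\delta=h+\delta\mathbf 1+\delta S$, where $S_{i\bar j}=f^\circ_{i\bar j}+\sum_pT^p_{i\bar j}$. By Proposition 4.1, $|S_{i\bar j}|\lesssim W_{ij}\lesssim\sqrt{\ell_i\ell_j}$. So (F2) gives $\frac12h\le h+\delta S\le2h$ for small $\delta$. This proves the assertions about $h_\delta$ and $Z_{pp}$.

By Lemma 3.3, $(\Lambda+\delta\mathbf 1)^{-1}h_\delta=O(\kappa)$. Its determinant is $\asymp1$, so its inverse is $O(\kappa)$ too. Therefore
$$
|Z_{pq}|\lesssim\kappa_{pq}\,\frac{\delta}{\ell_q+\delta}.
$$
This gives the second estimate, and also $Z=O(\kappa)$.

To obtain the constant $\pi$, we compare $Z$ with a Green matrix that has absorption along the $\alpha_r$. By the Lax–Milgram theorem there is $\psi_p\in H^1(X)$ with
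$$
\int_X(\nabla\psi_p\cdot\nabla\varphi+2\psi_p\varphi)\,dA+\sum_r\frac{\delta}{2\ell_r}\int_{\alpha_r}\psi_p\varphi=\int_{\alpha_p}\varphi
\qquad\text{for all }\varphi\in H^1(X).
$$
Testing with the negative part of $\psi_p$ shows that $\psi_p\ge0$. Put $Y_{pq}=\int_{\alpha_q}\psi_p$. Testing with $E_q$ gives
$$
Y_{pq}+\sum_r\frac\delta{2\ell_r}\int_{\alpha_r}\psi_pE_q=W_{pq}. \tag{5.2}
$$
Every term is nonnegative, and $E_q\ge1/\pi$ on $\alpha_q$. Hence
$$
0\le Y_{pq}\le W_{pq},\qquad \frac{\delta}{2\ell_q}Y_{pq}\le\pi W_{pq}. \tag{5.3}
$$

On $\alpha_r$ we have $E_q=\kappa_{rq}(1+O(\ell_r))$. Replacing $E_q$ by $\kappa_{rq}$ in (5.2) makes an error $O(\delta\sum_rW_{pr}\kappa_{rq})=O(\delta W_{pq})$. Thus, entrywise,
$$
Y+\tfrac\delta2Y\Lambda^{-1}\kappa=W+O(\delta W).
$$
Put $Y'=\frac12\Lambda^{-1}Y\Lambda^{-1}$. Multiply on the left by $\Lambda^{-1}$ and on the right by $\kappa^{-1}$. Since $h=2\Lambda\kappa^{-1}$, we get
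$$
Y'(h+\delta\mathbf 1)=\mathbf 1+O(\delta\kappa).
$$
Also $Y'S=\frac12(\Lambda^{-1}Y)(\Lambda^{-1}S)=O(\kappa)$. So $Y'h_\delta=\mathbf 1+O(\delta\kappa)$.

Multiplying on the right by $Z=O(\kappa)$ gives $\delta Y'=Z+O(\delta\kappa)$. By (5.3), $0\le\delta Y'_{pq}\le\pi\kappa_{pq}$, which finishes the proof. ∎

## 6. Proof of Theorem A

Let $\delta<\delta_1$. Since the coordinates are normal for $h$, the curvature of $h_\delta$ at $X$ is exactly
$$
R^\delta_{i\bar jk\bar l}=R_{i\bar jk\bar l}+\delta\big(f_{i\bar jk\bar l}-P_{i\bar jk\bar l}\big),
\qquad P_{i\bar jk\bar l}=\sum_{p,q}f_{ik\bar q}\,Z_{qp}\,\overline{f_{jl\bar p}} . \tag{6.1}
$$
Call an array indexed by $i\bar jk\bar l$ *negligible* if it is $O(\sqrt{W_{ij}W_{kl}})$. Its contraction with $H^{i\bar j}H^{k\bar l}$ is then $O(\|H\|^2)$. Localized arrays are negligible.

Since $\log\ell_p=-\log(-\rho^p)$, the chain rule gives
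$$
(\log\ell_p)_I=\sum_{\{I_1,\dots,I_r\}}(r-1)!\;T^p_{I_1}\cdots T^p_{I_r}, \tag{6.2}
$$
summed over the set partitions of the positions of $I$. Here $T^p_i=v^p_i$ and $T^p_{ik}=-3v^p_iv^p_k+B^p_{ik}$.

### The fourth derivatives

Fix $p$ and omit it from the notation. In (6.2), the coefficient of $v_iv_jv_kv_l$ is $6-12+9=3$. The full expansion is
$$
\begin{aligned}
(\log\ell_p)_{i\bar jk\bar l}={}&3v_iv_jv_kv_l+2\big(T_{i\bar l}v_kv_j+T_{k\bar j}v_iv_l\big)+T_{i\bar l}T_{k\bar j}\\
&+2\big(T_{i\bar j}v_kv_l+T_{k\bar l}v_iv_j\big)+T_{i\bar j}T_{k\bar l}+T_{i\bar jk\bar l}\\
&+v_iT_{\bar jk\bar l}+v_jT_{ik\bar l}+v_kT_{i\bar j\bar l}+v_lT_{i\bar jk}\\
&-B_{ik}v_jv_l-\overline{B_{jl}}\,v_iv_k+B_{ik}\overline{B_{jl}} .
\end{aligned}
$$
The last three lines are negligible:

* For the second line, use the first bound in (4.5) and $W_{pp}\asymp\ell_p$.
* For the third, use the second bound in (4.5). For example, $v_iT_{\bar jk\bar l}$ vanishes unless $i=p$, and then it is $O(\sqrt{W_{pj}W_{kl}})$.
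* For the fourth, use Proposition 4.1(c) and $W_{pi}W_{pj}\lesssim W_{ij}$.

Contract the first line with $H^{i\bar j}H^{k\bar l}$. Its first two terms give $3|H^{p\bar p}|^2+4T^p(\xi)$, where $\xi^i=H^{i\bar p}$. Its last term gives $\operatorname{tr}(T\bar HT\bar H)$, which is nonnegative because $T=(T_{i\bar j})\ge0$.

Sum over $p$, add the negligible array $f^\circ_{i\bar jk\bar l}$, and apply Lemma 5.2:
$$
f_{i\bar jk\bar l}H^{i\bar j}H^{k\bar l}\ \ge\ 3\sum_p|H^{p\bar p}|^2+4\sum_{p\ne q,\ \ell_q\le1/2}\kappa_{pq}|H^{p\bar q}|^2-C\|H\|^2. \tag{6.3}
$$

### The third derivatives

By (6.2), $f_{ik\bar q}=-v^q_iv^q_k+D_{ikq}$, where
$$
D_{ikq}=B^q_{ik}+f^\circ_{ik\bar q}+\sum_p\big(v^p_iT^p_{k\bar q}+v^p_kT^p_{i\bar q}+T^p_{ik\bar q}\big).
$$
Proposition 4.1 and (4.5) give $|D_{ikq}|\lesssim\sqrt{W_{iq}W_{kq}}$.

Every term of $P$ containing $D$ is negligible. For the terms with one factor $D$, use $|Z_{qp}|=|Z_{pq}|\lesssim\kappa_{pq}$ and (3.4):
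$$
|v^q_iv^q_kZ_{qp}D_{jlp}|\lesssim v^q_iv^q_k\sqrt{(W_{jp}\kappa_{pq})(W_{lp}\kappa_{pq})}\lesssim\sqrt{W_{ij}W_{kl}} .
$$
The other cross term is symmetric. For the terms with two factors, Lemma 5.3 and Lemma 3.2(a) give
$$
|D_{ikq}Z_{qp}D_{jlp}|\lesssim
\sqrt{\frac{W_{iq}W_{qp}W_{pj}}{\ell_q\ell_p}}\sqrt{\frac{W_{kq}W_{qp}W_{pl}}{\ell_q\ell_p}}\lesssim\sqrt{W_{ij}W_{kl}} .
$$

The remaining part of $P$ contracts to $\sum_{p,q}Z_{qp}(H^{q\bar p})^2$. We bound its coefficients by Lemma 5.3.

* If $p=q$, then $Z_{pp}\le1$.
* If $p\neq q$ and $\ell_q\le\frac12$, then $|Z_{qp}|=|Z_{pq}|\le4\kappa_{pq}$.
* If $p\neq q$ and $\ell_q>\frac12$, then $|Z_{qp}|\le4\kappa_{qp}\le8W_{pq}$.

Therefore
$$
P_{i\bar jk\bar l}H^{i\bar j}H^{k\bar l}\ \le\ \sum_p|H^{p\bar p}|^2+4\sum_{p\ne q,\ \ell_q\le1/2}\kappa_{pq}|H^{p\bar q}|^2+C\|H\|^2. \tag{6.4}
$$

### Conclusion

Substitute (6.3) and (6.4) into (6.1). The off-diagonal sums cancel. Lemma 5.1 then gives
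$$
\boxed{\,Q_{h_\delta}(H)\ \ge\ (1-C\delta)\,Q_h(H)+2\delta\sum_p|H^{p\bar p}|^2\,} \tag{6.5}
$$
with $C$ independent of $X$ and $\delta$. By Lemma 5.1, $Q_h(H)>0$ for $H\neq0$. Taking $\delta_0=\min(\delta_1,1/(2C))$ proves part 2.

For $H^{i\bar j}=\xi^i\bar\xi^j$, inequality (6.5) gives $Q_{h_\delta}(H)\ge2\delta\sum|\xi^p|^4\gtrsim\delta\,h_\delta(\xi,\xi)^2$. This bounds the holomorphic sectional curvature above by a negative constant. The Ricci curvature of a unit vector is a sum of sectional curvatures, one of which can be chosen holomorphic. This proves part 3.

For completeness, we check part 1 for every admissible $\chi$. Let $\mu=\sum\xi^i\mu_i$. By (4.1), its Teichmüller norm satisfies $\|\mu\|_T\le\|\mu\|_\infty\lesssim|\xi|$. Conversely, $v^i$ is represented by a quadratic differential of $L^1$ norm
$$
\frac1{2\ell_i}\int_X|\nu_i|\,dA\lesssim\frac1{\ell_i}\int_XE_i\,dA=\frac12.
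$$
So $\|\mu\|_T\asymp|\xi|$. Since $\delta\mathbf 1\le h_\delta\lesssim\mathbf 1$, the metric $h_\delta$ is bi-Lipschitz to the Teichmüller metric, with constants depending on $\delta$. In particular it is complete.

All components in (6.1) are $O(1)$, by (F3), (4.1) and the estimates above. Since $h_\delta\ge\delta\mathbf 1$, the curvature is bounded for each $\delta$.

Finally, the Weil–Petersson volume form is a constant multiple of $\prod d\ell_i\,d\tau_i$ in Fenchel–Nielsen coordinates (see [W3, §1.4]). Also $\det h_\delta/\det h\lesssim\prod\ell_i^{-1}$. Moduli space is covered by finitely many regions $\{0<\ell_i\le L,\ 0\le\tau_i\le\ell_i\}$, and $\prod\ell_i^{-1}d\ell_i\,d\tau_i$ is integrable on each. So the volume is finite. ∎

## 7. Proofs of the corollaries

Corollary B follows by rescaling $h_\delta$.

For Corollary C, fix $\chi$ and $\delta<\delta_0$. Choose $c$ with $c^{-1}d_T\le d_\delta\le c\,d_T$, where $d_\delta$ is the distance of $h_\delta$. By the Cartan–Hadamard theorem,
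$$
\exp_X^{-1}:(\mathcal T,d_\delta)\to T_X\mathcal T\cong\mathbb R^{2N}
$$
is a $1$-Lipschitz diffeomorphism. Hence $c^{-1}\exp_X^{-1}$ is $1$-Lipschitz for $d_T$.

Compose this map with a small homothety, and then with a fixed smooth degree-one map $\mathbb R^{2N}\to S^{2N}$ that is constant outside a ball. The resulting maps have degree one, are constant outside compact sets, and have arbitrarily small Lipschitz constants. This is the definition of hyperspherical, so part 1 follows.

For part 2 we use Gromov's cube inequality, proved in all dimensions by Wang, Xie and Yu [WXY]. It states that if a Riemannian $m$-cube has scalar curvature at least $k>0$, then some pair of opposite faces is at distance at most $2\pi\sqrt{(m-1)/k}$.

Put $r=R/(c\sqrt{2N})$. The cube $\exp_X([-r,r]^{2N})$ lies in the Teichmüller ball of radius $R$ about $X$. Its opposite faces are at $d_T$-distance at least $2r/c$. If $r\ge cAA'$, they are at $d$-distance at least $r/(cA)$. The minimum of the scalar curvature on the cube is therefore at most $4\pi^2(2N-1)c^2A^2/r^2$. ∎
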